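\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsthm,amssymb,amsmath,mathrsfs,float,hyperref}

\def\E{{\mathbb{E}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{frontmatter}

\title{Convex polytopes that have arbitrarily large Heesch numbers in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convex polygons that tile the plane fall into finitely many types. It is natural to ask whether convex tiles can be classified in every dimension, and whether their Heesch numbers are bounded in every dimension. In this article we answer both questions in the negative. We construct a dimension $d$ and a computable sequence of convex polytopes in $\E^d$, all with the same number of facets, for which it is undecidable which members tile $\E^d$ by congruent copies. The members that do not tile have arbitrarily large finite Heesch numbers. Our polytopes are slightly corrugated hexagonal prisms. We first show that the linear equations satisfied by the angles at a ridge determine the structure of all tilings by such a prism. We then use this structure to simulate one fixed set of Wang tiles together with a clock, whose period is stored in the angles of the prism.
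\end{abstract}

\begin{keyword}
tiling \sep convex polytope \sep Heesch number \sep undecidability
\end{keyword}

\end{frontmatter}

\section{Preliminaries}

A \emph{packing} of $\E^d$ by a convex polytope $P$ is a family of congruent copies of $P$, called \emph{tiles}, whose interiors are disjoint. It is a \emph{tiling} if it covers $\E^d$. Mirror images are allowed, and tiles need not meet face-to-face. For each tile we fix an isometry carrying $P$ onto it, called its \emph{placement}. A \emph{ridge} is a face of dimension $d-2$.

We say that $P$ can be \emph{surrounded $n$ times} if there is a finite packing, divided into layers $\mathscr{C}_0=\{P\},\mathscr{C}_1,\ldots,\mathscr{C}_n$, such that for $1\le j\le n$
\begin{enumerate}
\item each tile of $\mathscr{C}_j$ touches a tile of $\mathscr{C}_{j-1}$, and
\item the union of the layers before $\mathscr{C}_j$ lies in the interior of the union of the layers up to $\mathscr{C}_j$.
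\end{enumerate}
The supremum of such $n$ is the \emph{Heesch number} of $P$. Some authors also require these unions to be topological balls; we do not.

The number of tiles that can meet a given ball is bounded, by volume. If a ball meets $P$ and is not covered by the first $j$ layers, then it meets a tile of the next layer. So sufficiently many layers cover any given ball, and compactness shows that \emph{the Heesch number of $P$ is infinite exactly when $P$ tiles.}

Polytopes given to an algorithm have real algebraic coordinates. By Tarski's theorem \cite{Tar}, first-order statements about the real numbers with algebraic parameters are decidable. One such statement is that $P$ can be surrounded $n$ times.

A set $X\subset\{0,1\}^{\Z}$ is an \emph{effective subshift} if it consists of the sequences that avoid a recursively enumerable list of finite words. We will need the following result on Wang tiles.

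\begin{theorem}[Simulation Theorem \cite{AS,DRS}]\label{thm:sim}
For every effective subshift $X$ there is a finite set of Wang tiles, each with an output $0$ or $1$, with the following property. The arrays of outputs of its tilings are exactly the arrays whose rows are all equal to one sequence of $X$.
\end{theorem}

\subsection{Monohedral Tilings by Convex Polytopes}

In the plane, convex tiles are classified by finitely many systems of equations in their angles and sides. The fifteenth type of pentagon was found by Mann, McLoud-Mann and Von Derau \cite{MMV}, and Rao \cite{Rao} has given a computer-assisted proof that the list is complete. Convex bodies that tile by translations are characterized in every dimension by the theorem of Venkov and McMullen \cite{McM}. No comparable description is known for congruent copies when $d\ge3$.

Heesch's problem \cite{Man} asks whether finite Heesch numbers are bounded. For tiles that need not be convex, Ba\v si\'c and Slivkov\'a \cite{BS} showed that they are unbounded as the dimension grows, and Ba\v si\'c \cite{Bas} showed that they are unbounded in $\E^3$. Demaine and Langerman \cite{DL} proved that tiling $\E^3$ by one polycube is undecidable. For convex tiles, Maiti \cite{Mai} obtained unbounded Heesch numbers in the hyperbolic plane. D\v zuklevski \cite{Dzu} proved undecidability in the Euclidean plane when the number of convex prototiles is unlimited. He asks, following Yang and Zhang, what happens when this number is fixed. We know of no published result giving undecidability, or unbounded Heesch numbers, for a single convex body in a Euclidean space of fixed dimension. We will prove the following.

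\begin{theorem}\label{thm:main}
There are integers $d$ and $N$ and a computable sequence $P^2,P^3,\ldots$ of convex polytopes in $\E^d$, each with $N$ facets, such that the set of $q$ for which $P^q$ tiles $\E^d$ is undecidable.
\end{theorem}

\begin{corollary}\label{cor:heesch}
Convex polytopes with $N$ facets in $\E^d$ have arbitrarily large finite Heesch numbers.
\end{corollary}

\begin{corollary}\label{cor:types}
The convex polytopes with $N$ facets that tile $\E^d$ cannot be described by finitely many types, each given by polynomial equations and inequalities with algebraic coefficients.
\end{corollary}

Our starting point is the method of \cite{MMV}. There, finitely many species of nodes are possible, flat nodes included, and each way of fitting tiles together is turned into linear equations on angles and sides. We use the method in reverse, choosing the tile so that these equations exclude every arrangement but the intended ones. The interlocking roofs of our tiles are modeled on those of the Schmitt--Conway--Danzer biprism \cite{Dan}. Placing many constraints side by side in extra dimensions of one tile is in the spirit of Greenfeld and Tao \cite{GT}. The passage from undecidability to Heesch numbers is standard \cite{GS}.

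\section{Combinatorial Results Concerning Corrugated Prisms}

Identify $\E^2$ with $\mathbb{C}$, and let $\omega=e^{i\pi/3}$. The points of the triangular lattice $\mathcal{Z}=\Z[\omega]$ will be called \emph{sites}. Let $U$ be the set of the six sites of length $1$, and let $V=U\cup\{0\}$. A site $z$ \emph{sees} the seven sites of $z+V$. Let $H$ be the regular hexagon $\{x:\ip{u}{x}\le 1/2\text{ for }u\in U\}$, and let $D$ be its symmetry group. Let $\varphi$ be the function of period $1$ given by
\[
\varphi(t)=2t\quad(0\le t\le 1/3),\qquad \varphi(t)=1-t\quad(1/3\le t\le 1).
\]

A \emph{frame} consists of a basis $(\kappa_i)_{i\in I}$ of unit vectors of $\E^m$, a partition of $I$ into seven sets $I_v$ ($v\in V$) of the same size $k$, and positive \emph{amplitudes} $c_i$, not necessarily distinct. Put $t_i(y)=\ip{\kappa_i}{y}$ and $w_v=\sum_{i\in I_v}c_i\varphi(t_i)$. Let $\Pi\subset\E^m$ be the parallelepiped
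\[
0\le t_i\le 1\quad(i\in I_0),\qquad 1/3\le t_i\le 4/3\quad(i\notin I_0).
\]
For $\eps\ge0$ with $\eps\sum c_i<1/100$, the \emph{corrugated prism} is
\[
P_\eps=\bigl\{(x,y)\in\E^2\times\Pi:\ \ip{u}{x}\le \tfrac12+\eps\,(w_0(y)-w_u(y))\text{ for all }u\in U\bigr\}.
\]
On $\Pi$ the function $w_0$ is concave and each $w_u$ is convex. Hence $P_\eps$ is a convex polytope of dimension $d=m+2$, and $P_0=H\times\Pi$.

The part of the boundary where the inequality for $u$ is tight is a \emph{side}. The facets lying over the facets of $\Pi$ are \emph{cuts}, and each cut has an index $i$. The side $u$ \emph{carries} the indices in $I_0\cup I_u$. An index is \emph{central} if it lies in $I_0$, and \emph{lateral} otherwise. Each carried index contributes to $w_0-w_u$ a tent in the variable $t_i$, which rises from one cut with slope $c_i$ and from the opposite cut with slope $2c_i$. So for $\eps>0$ there are $6\cdot4^k+14k$ facets.

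A \emph{wave} is a pair $(t,c)$, where $t$ is an affine function on $\E^m$ with unit gradient, taken modulo integer constants, and $c>0$. A placement is \emph{aligned}, and lies in \emph{column} $z$, if it has the form
\[
(x,y)\mapsto(z+\rho x,\,h(y)),\qquad z\in\mathcal{Z},\quad \rho\in D,
\]
with $h$ an isometry of $\E^m$. Such a placement \emph{assigns} the waves $(t_i\circ h^{-1},c_i)$, $i\in I_v$, to the site $z+\rho v$. For an aligned tile $T$ we write $\Pi_T=h(\Pi)$. A \emph{wave system} attaches $k$ waves to every site in such a way that, for each $z$, some aligned placement in column $z$ assigns to the sites seen by $z$ exactly their waves.

\begin{lemma}\label{lem:exist}
If the frame has a wave system, then $P_\eps$ tiles $\E^d$.
\end{lemma}

\begin{proof}
Let $W_z=\sum c\,\varphi(t)$, summed over the waves at $z$. For each $y$, the hexagons
\[
\{x:\ip{u}{x-z}\le\tfrac12+\eps\,(W_z(y)-W_{z+u}(y))\text{ for all }u\in U\}
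\]
tile the plane, since they form the power diagram \cite{Aur} of $\mathcal{Z}$ with the small weights $2\eps W_z(y)$. As $y$ varies, the hexagon at $z$ sweeps out a column. Cut this column along the hyperplanes $t\in\Z$ for the waves at $z$, and $t\in1/3+\Z$ for the waves at the six neighbors of $z$. These $7k$ functions are affine coordinates on $\E^m$, and every piece is congruent to $P_\eps$.
\end{proof}

The converse requires the frame to be \emph{generic}, by which we mean that the following hold.
\begin{enumerate}
\item[(G1)] No sum of dihedral angles of $\Pi$ (repetitions allowed) that is at most $2\pi$ is congruent to $\pm2\pi/3$ modulo $\pi/2$.
\item[(G2)] The number $1$ is not in the $\Q$-span of the numbers $\ip{\kappa_i}{\kappa_j}$, $i\ne j$.
\item[(G3)] The distinct amplitudes are linearly independent over the field generated by these numbers.
\end{enumerate}
Call an integer combination of the products $c_j\ip{\kappa_i}{\kappa_j}$, $i\neq j$, a \emph{cross term}. By (G2) and (G3),
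\begin{equation}\label{eqn:cross}
\text{if }\textstyle\sum_c n_c\,c\text{ is a cross term, with }n_c\in\Z,\text{ then every }n_c=0,
\end{equation}
where $c$ runs over the distinct amplitudes. Until the end of Section \ref{sec:tilings} the frame is generic.

There are four kinds of ridges, listed in Table \ref{tab:ridges}. A rim is \emph{active} if its side carries the index $i$ of its cut. In that case $\sigma c_i$, with $\sigma\in\{1,2\}$, denotes the slope of the tent at that cut. For the other rims $\sigma=0$. The angles follow from the outward normals, which are $u-\eps\nabla(w_0-w_u)$ on a side and $\pm\kappa_i$ on a cut.

\begin{table}[H]\centering\small
\begin{tabular}{|l|l|l|}\hline
Ridge & Lies between & Dihedral angle, up to $O(\eps^2)$\\\hline\hline
corner & two adjacent sides & $2\pi/3$\\
crease of index $i$ & two facets of one side & $\pi-3c_i\eps$\\
rim of index $i$ & a side and a cut & $\pi/2+(\sigma c_i+\text{cross term})\,\eps$\\
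inner ridge & two cuts & a dihedral angle of $\Pi$\\\hline
\end{tabular}
\caption{The ridges of $P_\eps$}\label{tab:ridges}
\end{table}

A point of a ridge in a tiling is a \emph{node} if it avoids every face that meets this ridge in dimension less than $d-2$. Nodes are dense in the ridge. In the plane normal to the ridge at a node, each tile through the node appears as a wedge. Its angle is a dihedral angle of $P_\eps$ or the flat angle $\pi$, and these angles sum to $2\pi$. The same holds at interior points of the region covered by a packing.

\begin{lemma}[The Node Lemma]\label{lem:node}
For all sufficiently small $\eps>0$ the following hold.
\begin{enumerate}
\item A node on a corner consists of exactly three corners. This is also true for $\eps=0$.
\item A node on a crease or an active rim consists of exactly one crease and two active rims, all three of the same amplitude.
\end{enumerate}
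\end{lemma}

\begin{proof}
The angles are bounded away from $0$, so only finitely many species of nodes need be considered. The angle sum of a species has the form $a+b\eps+O(\eps^2)$. For small $\eps>0$ it can equal $2\pi$ only if $a=2\pi$ and $b=0$. By (G1), the equation $a=2\pi$ forces the number of corners to be $0$ or $3$. This proves Part 1.

In the absence of corners, the equation $b=0$ and (\ref{eqn:cross}) give, for each amplitude $c$,
\[
\sum_{\text{active rims of amplitude }c}\sigma\ =\ 3\cdot\#\{\text{creases of amplitude }c\}.
\]
If either side is nonzero, there are at least one crease and two active rims of amplitude $c$. These already contribute $2\pi$ to $a$, so nothing else is present.
\end{proof}

\section{Possible Tilings by Corrugated Prisms}\label{sec:tilings}

The goal of this section is the following converse to Lemma \ref{lem:exist}.

\begin{theorem}\label{thm:rigid}
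Given a generic frame with algebraic data, one can compute a rational $\eps>0$ such that $P_\eps$ tiles $\E^d$ if and only if the frame has a wave system.
\end{theorem}

We first study what happens as $\eps\to0$. For infinitely many $n$, let $\mathscr{T}_n$ be a packing by $P_{1/n}$ that contains $P_{1/n}$ with the identity placement and covers the ball of radius $n$ about the origin. Along a subsequence the placements converge, and give a tiling $\mathscr{T}$ by $P_0$. We call $\mathscr{T}$ a \emph{limit tiling}, and write $T_n$ for the tile of $\mathscr{T}_n$ that converges to $T\in\mathscr{T}$.

The tiles of $\mathscr{T}$ retain their sides, cuts, rims and creases as markings. Thus the crease of index $i$ on a side is the part of that side lying over the peak of the tent. A point of one of these sets is \emph{generic} if it avoids all lower-dimensional intersections with the marked sets and their faces.

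Part 2 of the Node Lemma holds at generic points of $\mathscr{T}$. Indeed, such a point is a limit of nodes of $\mathscr{T}_n$. After passing to a subsequence, the three tiles at these nodes and their ridges converge.

\subsection{Adjacency Conditions for Columns}

\begin{lemma}\label{lem:aligned}
Every tile of a limit tiling is aligned.
\end{lemma}

\begin{proof}
Let $T$ be aligned, and let $y\in\Pi_T$ be generic. By Part 1 of the Node Lemma, two more tiles have corners at each vertex of the hexagon of $T$ over $y$. These corners are parallel to $\E^m$, and the three hexagons fill the angle at the vertex. So the two tiles are aligned. Repeating this for almost every $y$, we find that aligned tiles cover $\E^2\times\Pi_T$. The same argument applies to any tile, in its own coordinates.

The aligned tiles therefore cover exactly a set $\E^2\times Y$, where $Y$ is a nonempty, locally finite union of parallelepipeds. Suppose $Y\neq\E^m$. A generic boundary point $y$ of $Y$ lies in a facet of some $\Pi_T$. Some side of $T$ carries the index of this facet, so $T$ has an active rim over $y$. A generic point $p$ of that rim lies in the relative interior of a crease of a tile $T'$. The tiles aligned with $T'$ cover a neighborhood of $p$, so $T$ is one of them. Hence $T'$ is aligned and $y$ is interior to $\Pi_{T'}\subset Y$, a contradiction.
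\end{proof}

Let $z,z'$ be adjacent sites, and let $z'',z'''$ be their two common neighbors. For a tile $T$ in column $z$ or $z'$, let
\[
g^T=W_z+W_{z'}-W_{z''}-W_{z'''},
\]
computed from the waves that $T$ assigns. In a corrugated prism with the same placement, the edge of the hexagon that separates $z$ from $z'$ has length $(1+2\eps g^T)/\sqrt3$.

\begin{lemma}[The Matching Lemma]\label{lem:match}
In a limit tiling, the following hold.
\begin{enumerate}
\item If $T$ and $T'$ lie in columns $z$ and $z'$, then $g^T=g^{T'}$ on the interior of $\Pi_T\cap\Pi_{T'}$.
\item Over a generic point of a hyperplane of $\E^m$, column $z$ has a crease facing $z'$ if and only if column $z'$ has an active rim facing $z$. In that case both tiles of column $z'$ have active rims there, with the amplitude of the crease. Their indices are lateral if the crease is central, and central if it is lateral.
\end{enumerate}
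\end{lemma}

\begin{proof}
Put $\eps=1/n$. Take a generic $y\in\Pi_T\cap\Pi_{T'}$, and consider the corresponding edge of a hexagonal slice of $T_n$. By the Node Lemma, both endpoints lie on corners of $T'_n$. A corner makes an angle $O(\eps)$ with the $\E^m$-direction of each tile to which it belongs, so these directions differ by $O(\eps)$. In the coordinates of $T'_n$, the two endpoints therefore lie over points at distance $O(\eps)$. The distance between the endpoints is thus within $O(\eps^2)$ of the length of the nearby edge of $T'_n$. Comparing the terms of order $\eps$ gives Part 1.

In Part 2, all but the last sentence is the Node Lemma. Add the two normal derivatives of $g$ pointing away from the hyperplane. Computed at the crease, the sum is $-3c$ if the crease is central and $+3c$ if it is lateral. Computed in column $z'$, each tile contributes a cross term, together with $+\sigma c$ if its index is central or $-\sigma c$ if it is lateral. The two computations agree by Part 1. Since $\sigma\in\{1,2\}$, (\ref{eqn:cross}) determines both signs.
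\end{proof}

\begin{lemma}\label{lem:global}
In a limit tiling, any two tiles that see a site $z$ assign the same waves to it.
\end{lemma}

\begin{proof}
We first show that central creases extend to whole hyperplanes. Let the hyperplane $L\subset\E^m$ lie under a central crease of amplitude $c$ in column $z$. Let $S\subset L$ be the union of the projections of all such creases over $L$. Suppose $S\ne L$, and let $y$ be a generic point of the boundary of $S$ in $L$. Then $y$ lies under the crease of a tile $T$ and in the relative interior of a facet $\Phi$ of $\Pi_T$. Near $y$, each of $L$ and $\Phi$ cuts the other in half. Let $L^+$ be the half of $L$ in $\Pi_T$.

Choose a neighbor $z'$ such that the side of $T$ facing $z'$ carries the index of $\Phi$. By the Matching Lemma, column $z'$ has cuts over $L^+$, and it has tiles $T_1,T_2$ with creases over the two halves of $\Phi$. As $y$ is generic, any facet of $\Pi_{T_j}$ through $y$ contains $L\cap\Phi$ near $y$. The waves of a tile are independent, so there is at most one such facet, and it is transverse to $\Phi$. Thus $\Pi_{T_j}$ is a ball or a half-ball near $y$. The cut over $L^+$ rules out a ball. A half-ball contains only one half of $\Phi$, so $T_1\ne T_2$ and the half-balls are complementary. Their common boundary contains $L^+$, and so it is $L$. Hence $T_1$ has an active lateral rim of amplitude $c$, facing $z$, over a whole neighborhood of $y$ in $L$. By the Matching Lemma $y$ is interior to $S$, a contradiction.

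So $S=L$. The tiles of a neighboring column along $L$ have their opposite cuts at distance $1$ from $L$, and there column $z$ again has central creases of amplitude $c$. The central creases of column $z$ therefore lie over complete families of parallel hyperplanes with unit spacing. Each family has area $1$ per unit volume. The central creases of one tile project to a total area of $k\operatorname{vol}(\Pi)$, so there are exactly $k$ families. The $k$ waves that any tile assigns to $z$ have independent gradients, and each takes the value $1/3$ modulo $1$ on one of these families. So the tile assigns one wave to each family. This determines its waves at $z$, except that each $t$ might be replaced by $2/3-t$.

Let $T$ and $T'$ lie in column $z$ and an adjacent column, with overlapping projections. The functions $g^T$ and $g^{T'}$ are sums over the same $4k$ independent families. Replacing $t$ by $2/3-t$ changes the possible slopes of $\varphi(t)$ from $\{2,-1\}$ to $\{-2,1\}$. By Part 1 of the Matching Lemma, $T$ and $T'$ therefore assign the same waves to $z$. Finally, a generic point under any cut of column $z$ lies under a crease, and hence is interior to $\Pi_{T'}$ for a tile $T'$ of some neighboring column. So the waves assigned to $z$ do not change across the cut. The lemma follows.
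\end{proof}

\subsection{From Limit Tilings to Exact Tilings}

Call two tiles \emph{compatible} if, after the first placement is moved to the identity, the second is aligned, lies in a column of $V$, and assigns the same waves as the first to every site that both see.

\begin{lemma}\label{lem:exact}
For all sufficiently large $n$ the following holds. If a packing by $P_{1/n}$ contains $P_{1/n}$ with the identity placement and covers the ball of radius $n$ about the origin, then every tile touching $P_{1/n}$ is compatible with it.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, with a limit tiling $\mathscr{T}$ as in Lemmas \ref{lem:aligned} and \ref{lem:global}. It suffices to show that if $T,T'\in\mathscr{T}$ lie in equal or adjacent columns, then $T_n$ and $T_n'$ are compatible for large $n$. Put $\eps=1/n$. Each tile of $\mathscr{T}_n$ has its own plane $\E^2$, its own six vectors $u$, and its own waves, which we regard as functions on $\E^d$.

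Let $z,z',z''$ be mutually adjacent. Choose $y_0$ at which each of the $3k$ waves at these sites has a value in $\Z\cup(1/3+\Z)$, while no other wave seen by them does. The corresponding $3k$ hyperplanes divide a small ball about $y_0$ into orthants. Let $O$ be one of these, and let $T,T',T''$ be the tiles over $O$ in the three columns. We claim that $T_n,T_n',T_n''$ are aligned with one another exactly as in the limit, and assign the same waves to $z,z',z''$.

Consider a wave $j$ at $z$ or $z'$. Over the corresponding facet of $O$, one of $T,T'$ has a crease and the other has an active rim. By the Node Lemma, the crease and the rim of $T_n$ and $T_n'$ span the same subspace of codimension $2$. The facets of these two tiles that face each other over $O$ lie in a common hyperplane. Their outward normals are
\[
\nu=u-\eps\sum_l b_l\kappa_l,\qquad \nu'=u'+\eps\sum_l b_l\kappa'_l .
\]
Here $l$ runs over the $2k$ waves at $z$ and $z'$, the $b_l$ are the slopes of $W_z-W_{z'}$ over $O$, and $\kappa_l,\kappa_l'$ are the gradients belonging to the two tiles. The families $(\kappa_l)$ and $(\kappa'_l)$ have the same Gram matrix, because both matrices are constants of the frame and they agree in the limit. Also $u\perp\kappa_l$ and $u'\perp\kappa'_l$. Hence $|\nu|=|\nu'|$, so $\nu'=-\nu$, and
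\[
\ip{\kappa_j}{\nu}=-\eps\sum_l b_l\ip{\kappa_l}{\kappa_j}=\ip{\kappa'_j}{\nu}.
\]
The unit vectors $\kappa_j$ and $\kappa'_j$ both lie in the plane normal to the common ridge, as does $\nu$. They are close to each other and nearly perpendicular to $\nu$. So $\kappa_j=\kappa_j'$. The two waves have the same value modulo $1$ on the ridge, so they coincide. Since this holds for every $j$, we also get $u'=-u$.

Apply this to all three pairs. Let $u_1,u_2,u_3$ be the resulting unit vectors pointing from $T_n$ to $T_n'$, from $T'_n$ to $T_n''$, and from $T_n''$ to $T_n$. Any two of them span the plane $\E^2$ of one of the tiles and make an angle $2\pi/3$. Thus $u_1+u_2+u_3=0$, and the three planes are parallel. The three tiles share a corner over $O$. Its position relative to the center of each hexagon is given by the waves at $z,z',z''$, just as in Lemma \ref{lem:exist}. So the centers differ by exactly the lattice vectors. This proves the claim.

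Now let two tiles of column $z$ be adjacent across a cut. We may choose $z'$, $z''$ and $y_0$ so that these tiles lie over two adjacent orthants, while one tile of column $z'$ has a crease there and lies over both. By the claim, for large $n$ the approximating tiles are exactly aligned and assign the same waves to $z$. By following a finite chain, the same is true of any two given tiles of column $z$. The claim also shows that each tile agrees, at each neighboring site $z'$, with some tile of column $z'$. Together these facts give compatibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The assertion of Lemma \ref{lem:exact} for a given $n$ involves only the boundedly many tiles that meet a fixed ball. It is therefore decidable, and we can search for an $n>100\sum c_i$ for which it holds. Put $\eps=1/n$.

In a tiling by $P_\eps$, any two touching tiles are then compatible. After an isometry all tiles are aligned. The tiles of column $z$ cover $\{z\}\times\E^m$, so they are connected by chains of touching tiles and all assign the same waves. Adjacent columns contain touching tiles, so their assignments agree. This is a wave system. The converse is Lemma \ref{lem:exist}.
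\end{proof}

\section{An algorithm for constructing the prototiles}

Fix a recursively enumerable, undecidable set $K\subset\{2,3,\ldots\}$. Let $X$ be the effective subshift that forbids the words $01^q0$ for $q\in K$. The polytope $P^q$ is obtained by the following procedure.
\begin{enumerate}
\item Encode the Wang tiles given by Theorem \ref{thm:sim} as a periodic coloring problem.
\item Attach a periodic linkage, the clock, whose lengths depend on $q$.
\item Draw the coloring problem and the clock on the lattice $\mathcal{Z}$.
\item Turn the drawing into a generic frame.
\item Compute $\eps$ from Theorem \ref{thm:rigid}, and put $P^q=P_\eps$.
\end{enumerate}
The graphs and the drawing do not depend on $q$. This is why the dimension and the number of facets stay fixed.

\subsection{The coloring problem}

We consider graphs whose edges are labeled $=$ or $\neq$. A \emph{coloring} gives each vertex a color in $\{1,2,3\}$ and respects these labels.

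\begin{lemma}\label{lem:graph}
There is a locally finite, $\Z^2$-periodic plane graph $G$, with one distinguished vertex $s_{n,l}$ (a \emph{station}) for each $(n,l)\in\Z^2$, with the following property. A choice of colors for the stations extends to $G$ if and only if, for some color $a$, the array that is $1$ where $s_{n,l}$ has color $a$ and $0$ elsewhere has all its rows equal to one sequence of $X$.
\end{lemma}

\begin{proof}
For each cell of $\Z^2$, take one Boolean variable for each Wang tile and one variable $b$ for the output. A periodic family of clauses expresses that each cell has exactly one tile, that adjacent tiles match, and that $b$ is the output. Apply the standard reduction from satisfiability to $3$-coloring \cite{GJS} cell by cell. Each cell has a triangle whose colors are named true, false and neutral, and the triangles of adjacent cells are joined by $=$ edges. Each variable has two vertices $b,\bar b$, which are colored true and false in some order.

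For the output variable $b$, add a station $s$ and a vertex $w$. By $\ne$ edges, join $s$ to $\bar b$, and join $w$ to $b$, to $s$ and to the false vertex. If $b$ is true, then $w$ is neutral and $s$ must be true. If $b$ is false, then $s$ may have exactly the other two colors. Finally, draw the graph periodically and replace each crossing by the planar crossover gadget of \cite{GJS}.
\end{proof}

\subsection{The clock}\label{subsec:clock}

Let $q\ge2$ and $\theta=\pi/(3q)$. Each row of stations $s_n$ receives its own linkage. It has \emph{joints} $A_n$ for $n\in\frac12\Z$, joints $B_n$ and $R_n$ for $n\in\Z$, and the \emph{bars} in Table \ref{tab:bars}. This is a plane graph. The $A_n$ form a strip of triangles with the integer indices along one border, and the \emph{tethers} $A_nB_nR_n$ join that border to the path of the $R_n$.

We use three copies of the linkage, called \emph{layers} $1$, $2$ and $3$. The lengths of the tether bars depend on the layer and on the coloring of $G$.

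\begin{table}[H]\centering\small
\begin{tabular}{|l|l|}\hline
Bar & Length in layer $i$\\\hline\hline
$A_nA_{n+1/2}$ & $\theta$\\
$A_nA_{n+1}$ & $2\theta$\\
$R_nR_{n+1}$ & $0$\\
$A_nB_n$ and $B_nR_n$ & $(q-1)\theta/2$ if $s_n$ has color $i$, and $\pi/2$ otherwise\\\hline
\end{tabular}
\caption{The bars of the clock}\label{tab:bars}
\end{table}

A \emph{realization} of a layer assigns unit vectors to the joints so that the angle along each bar equals its length. A tether with bars of length $(q-1)\theta/2$ is \emph{short}.

\begin{lemma}\label{lem:clock}
\begin{enumerate}
\item In a realization in any Euclidean space, the tethers at $0$ and $n$ cannot both be short if $q\le n\le 2q$. Only the joints with indices in $[0,2q]$ are needed for this.
\item If $G$ has a coloring in which $s_{n,l}$ and $s_{n',l}$ have different colors whenever $q\le n'-n\le2q$, then $q\notin K$.
\item If $q\notin K$, then $G$ has a coloring for which all three layers have realizations in $\E^3$.
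\end{enumerate}
\end{lemma}

\begin{proof}
The angles $\theta,\theta,2\theta$ give $|A_{n-1/2}+A_{n+1/2}-2\cos\theta\,A_n|^2=0$. So the $A_n$ advance along a great circle, by $2\pi/(3q)$ per unit of $n$. For $q\le n\le2q$ the angle between $A_0$ and $A_n$ is at least $2\pi/3$. All the $R_n$ are equal, so two short tethers would bound this angle by $2(q-1)\theta<2\pi/3$. This proves Part 1.

In Part 2, the stations $n$, $n+q$ and $n+2q$ of a row have distinct colors. So the row has period $3q$, and each color occupies $q$ residues modulo $3q$. Any two residues of one color are at circular distance less than $q$. Measured from one of them, they all lie in $(-q,q)$, where distances are less than $2q$ and hence less than $q$. So they are consecutive. By Lemma \ref{lem:graph}, a sequence of $X$ contains $01^q0$, and therefore $q\notin K$.

In Part 3, color every row periodically with $q$ consecutive stations of each color. The sequence with period $1^q0^{2q}$ lies in $X$, so this extends to $G$. In layer $i$, place the $A_n$ on a great circle. The $A_n$ whose stations have color $i$ lie in an arc of length $2(q-1)\theta$. Let all the $R_n$ be its midpoint. For these stations, $B_n$ can be placed at angle $(q-1)\theta/2$ from both $A_n$ and $R_n$. For the others, take $B_n$ perpendicular to both.
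\end{proof}

\subsection{The frame}

Let $\Gamma=(2+\omega)\mathcal{Z}$. This sublattice has index $7$, and $V$ is a complete set of residues modulo $\Gamma$. So every site sees exactly one site of each residue class.

Draw $G$ periodically with a small disk for each vertex. Separately, draw the clocks periodically with a small disk for each joint, so that the midpoints of the two bars at $B_n$ lie inside the disk of $s_n$. The two drawings may cross each other. Make the lattice very fine, with period lattice $\Lambda\subset\Gamma$, and let the edges and bars follow lattice paths. The \emph{territory} of a vertex or joint consists of the sites in its disk and in the nearer half of each incident path. Measuring distance along lattice edges, we obtain the following.
\begin{enumerate}
\item Territories are finite and connected. Within each drawing they are disjoint, and the territories of the ends of an edge or bar contain adjacent sites.
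\item A ball of radius $3$ meets at most two vertex territories, and if it meets two then they are joined by an edge. The same is true of joint territories and bars.
\item A ball of radius $3$ that meets the territories of both ends of a tether bar lies in the territory of the corresponding station.
\end{enumerate}
Orient the bars periodically.

A \emph{room} is a copy of $\E^{18}=\mathbb{R}e\oplus\E^3\oplus\E^{14}$, where $|e|=1$. Index an orthonormal basis $a_z,b_z$ of $\E^{14}$ by the classes of sites $z$ modulo $\Gamma$. Let $0<\tau<1$. Suppose for the moment that we have a coloring of $G$ and realizations of all the layers in $\E^3$. For layer $i$ we attach the following unit vectors of a room to the sites.
\begin{itemize}
\item Each site $z$ has a \emph{marker} $\alpha_z=\tau e+\sqrt{1-\tau^2}\,a_z$. Its label records $z$ modulo $\Lambda$ and whether it is \emph{marked}. It is marked when $z$ lies in the territory of a vertex of color $i$.
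\item Each site $z$ has a \emph{carrier} $\beta_z=\tau v_z+\sqrt{1-\tau^2}\,b_z$. Here $v_z=(e+J)/\sqrt2$ if $z$ lies in the territory of a joint realized by the vector $J$, and $v_z=e$ otherwise.
\item Each site $z\in\Gamma$ has four \emph{fillers}, namely $e$ and an orthonormal basis $f_1,f_2,f_3$ of $\E^3$. If the ball of radius $2$ about $z$ meets one joint territory, then $f_1$ is the vector of that joint. If it meets two, joined by a bar of length $\phi$, their vectors are $f_1$ and $\cos\phi\,f_1+\sin\phi\,f_2$, in the order of the bar.
\end{itemize}
All carriers share one label, and all fillers share another.

A site $p$ sees $7$ markers, $7$ carriers and $4$ fillers, and these form a basis of the room. Their labels and their Gram matrix are determined by $p$ modulo $\Lambda$, by $i$, and by the colors of the at most two vertices whose territories meet the ball of radius $3$ about $p$. Any two admissible colorings of one vertex, or of one edge, differ by a permutation of the colors. So the three labeled bases seen by $p$ in the three layers are always the same, up to order and isometry. They can be written down without a global solution: choose colors for these vertices that satisfy their edge, and vectors for the at most two nearby joints that satisfy their bar.

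Now let $\E^m$ be the orthogonal sum of rooms $(p,i)$, for $p\in\mathcal{Z}/\Lambda$ and $i\in\{1,2,3\}$. In the room $(p,i)$ take the $i$th labeled basis seen by $p$, and put the vectors attached to $p+v$ into $I_v$. Give different labels different amplitudes. This is a frame, with
\[
m=54\,|\mathcal{Z}/\Lambda|,\qquad k=m/7 .
\]
Neither number depends on $q$. Within a room, every marker has positive inner product with every marker and every carrier.

It remains to choose $\tau$ and the amplitudes. Consider vectors $Y_z$, indexed by the sites in the joint territories, and the equations
\begin{equation}\label{eqn:approx}
\ip{Y_z}{Y_{z'}}=\tau^2\cos\phi+3(1-\tau^2)\,\delta_{zz'}
\end{equation}
for equal or adjacent $z,z'$. Here $\phi=0$ within a territory, and $\phi$ is the length of the bar between two different territories. We require the following.
\begin{enumerate}
\item[(C)] If $q\le n\le2q$, Equations \ref{eqn:approx} for the joints of one row with indices in $[0,2q]$ have no solution, in any Euclidean space, in which the tethers at $0$ and $n$ are short.
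\end{enumerate}
For $\tau=1$ a solution is constant on each territory, so (C) is Part 1 of Lemma \ref{lem:clock}. Only finitely many bounded vectors are involved. By compactness, (C) holds for all $\tau$ close to $1$.

\begin{lemma}\label{lem:generic}
One can compute algebraic values of $\tau$ and of the amplitudes for which \textup{(C)} holds and the frame is generic.
\end{lemma}

\begin{proof}
Each inner product $\ip{\kappa_i}{\kappa_j}$ with $i\ne j$ has the form $\tau g$ or $\tau^2g$. Here $|g|\le1$, and $g$ lies in a real number field $F$ that does not depend on $\tau$. So (G2) holds whenever $\tau$ has degree at least $3$ over $F$, and such $\tau$ are dense.

The dihedral angles of $\Pi$ are the numbers $\arccos(\pm\ip{\kappa_i}{\kappa_j})$. They are analytic in $\tau\in(-1,1)$ and equal $\pi/2$ at $\tau=0$. On a compact subinterval of $(0,1)$ they are bounded away from $0$, so (G1) concerns only finitely many sums. No sum is constantly equal to a forbidden value, because at $\tau=0$ it is a multiple of $\pi/2$. So (G1) excludes only finitely many $\tau$ in the subinterval.

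A suitable algebraic $\tau$ therefore exists. Conditions (C), (G1) and the degree condition are decidable, so it can be found by search. For (G3), use distinct powers of $2^{1/\ell}$ lying in $[1,2)$, where $\ell$ is a prime larger than both $[F(\tau):\Q]$ and the number of labels.
\end{proof}

\begin{lemma}\label{lem:equiv}
The frame has a wave system if and only if $q\notin K$.
\end{lemma}

\begin{proof}
Suppose $q\notin K$. Take the coloring and realizations of Lemma \ref{lem:clock}, Part 3, and form the markers, carriers and fillers of each layer. For each $g$ in a set of representatives of $\mathcal{Z}/\Lambda$, shift the sites of layer $i$ by $g$ and place its vectors in the room $(g,i)$. Each vector $\kappa$ gives a wave $\ip{\kappa}{y}$ with the amplitude of its label. In the three rooms $(g,i)$, a site $z$ sees the three bases belonging to $p=z-g$. As $g$ varies, $p$ runs through $\mathcal{Z}/\Lambda$. So the waves seen by $z$ form an isometric copy of the frame, and we have a wave system.

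Conversely, take a wave system, and identify each wave with its gradient. Its amplitude reveals its label. Call two markers at adjacent sites \emph{linked} if they are not orthogonal. This happens exactly when they lie in the same room of a placement that sees both. So linking is a bijection between the markers of adjacent sites, and it is consistent around every triangle of the lattice. The markers therefore split into \emph{sheets}, each containing one marker at every site.

Suppose the placement in column $z$ has planar part $\rho\in D$. Within a sheet, the position label at $z+\rho v$ exceeds the one at $z$ by $v$. Adjacent columns see a common triangle, and $V$ injects into $\mathcal{Z}/\Lambda$. So they have the same $\rho$, and after applying a symmetry of the lattice we may assume that $\rho$ is always the identity. On each sheet the position label of the marker at $z$ is then $z$ plus a constant. Exactly three sheets have constant $0$. In the placement in column $z$, they occupy the three rooms $(z,i)$.

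At a site in the territory of a vertex, exactly one of these three sheets is marked. It is the same sheet at adjacent sites of that territory. Across an edge of $G$, the marked sheets are equal or different as the edge prescribes. Numbering the three sheets thus gives a coloring of $G$.

Fix sheet $i$. Let $\alpha_z$ be its marker at $z$, and let $\beta_z$ be the unique carrier at $z$ that is not orthogonal to $\alpha_z$. Put $Y_z=\sqrt2\,\beta_z-\alpha_z$ for $z$ in the joint territories. In a room of the frame, this combination is
\[
\tau J+\sqrt{1-\tau^2}\,(\sqrt2\,b_z-a_z).
\]
So the $Y_z$ satisfy Equations \ref{eqn:approx}, and the tether at a station is short exactly when the station has color $i$. By (C) and the periodicity of the drawing, two stations of one row at a distance between $q$ and $2q$ cannot both have color $i$. Part 2 of Lemma \ref{lem:clock} gives $q\notin K$.
\end{proof}

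\subsection{Summary of results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every step of the procedure is effective. The polytopes $P^q$ all have dimension $d=m+2$ and $N=6\cdot4^k+14k$ facets. By Theorem \ref{thm:rigid} and Lemma \ref{lem:equiv}, $P^q$ tiles $\E^d$ if and only if $q\notin K$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:heesch} and \ref{cor:types}]
For $q\in K$, the Heesch number of $P^q$ is finite. If these numbers were all at most $h$, we could decide whether $q\in K$ by testing whether $P^q$ can be surrounded $h+1$ times. A finite list of types would likewise decide whether $P^q$ tiles, by Tarski's theorem. Both conclusions contradict the choice of $K$.
\end{proof}

The same argument shows that the Heesch numbers of the $P^q$ with $q\in K$ are not bounded by any computable function of $q$.

\section{Future Work: Small Dimensions}

The dimension $d$ depends on the Wang tiles of Theorem \ref{thm:sim} and on the drawing. It is very large, and we have not computed it. It would be interesting to know the least dimension in which Theorem \ref{thm:main} or Corollary \ref{cor:heesch} holds. In particular, our method says nothing about $\E^3$, nor about the planar form of the question in \cite{Dzu}. We also do not know whether the layers surrounding our tiles can be chosen so that their successive unions are topological balls.

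\end{document}
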